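# Polygonal minimal surfaces in symmetric spaces

Claude

*Autonomous unpublished manuscript*

ABSTRACT

We extend the Chern–Osserman theory to every symmetric space of nonpositive curvature. A complete minimal surface has finite total curvature if and only if it is algebraic, and if and only if it is proper, has finite topology and stays near finitely many flat planes. Each end then determines a polygon, that is, a closed geodesic of the Tits boundary, and the lengths of these polygons give the total curvature. In rank two, these surfaces are exactly the asymptotically flat ones. For rank two spaces of noncompact type we also solve the asymptotic Plateau problem for every simple polygon, with no positivity or convexity assumption.

**Contents**

1. Introduction
2. Preliminaries
3. The ends of algebraic surfaces
4. Surfaces with quadratic area growth
5. The area growth of polygonal surfaces
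6. The Plateau problem in rank two
7. Main theorem

## 1. Introduction

### 1.1. General context

Three finiteness properties keep appearing together in the study of complete minimal surfaces: the total curvature is finite, the holomorphic data are meromorphic, and the boundary at infinity is a polygon. Links between them are known in Euclidean spaces, in $\mathbf H^2\times\mathbb R$, and for affine spheres in $\mathbb R^3$. Moriani [24] recently proved that a complete maximal surface in $\mathbf H^{2,n}$ has finite total curvature exactly when it is bounded by a lightlike polygon, and exactly when it is asymptotically flat.

Affine spheres and maximal surfaces have Gauss maps which are minimal surfaces in symmetric spaces of rank two. All these results therefore concern special families of minimal surfaces in particular symmetric spaces. This raises two questions.

- Is there a single theorem, valid for all minimal surfaces in all symmetric spaces?
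- Which polygons bound a minimal surface of finite total curvature?

We answer the first question in every rank. We answer the second for simple polygons in rank two.

### 1.2. Main theorem

Let $X$ be a simply connected symmetric space of nonpositive curvature. A Euclidean factor is allowed. Fix $o\in X$, put $r=d(o,\cdot)$, and let $B_R=\{r<R\}$.

A *minimal surface* is a nonconstant conformal harmonic map $u:\Sigma\to X$ from a connected Riemann surface. Branch points are allowed, and one of order $m$ contributes $-2\pi m$ to the total curvature. We say that the surface is

- *polygonal* if $\Sigma$ has finite topology, $u$ is proper, and the distance from $u$ to some finite union of flat planes is $O(r^\alpha)$ at infinity, for some $\alpha<1$;
- *algebraic* if $\Sigma$ is a compact Riemann surface minus finitely many points, and the holomorphic differentials $P(\partial u)$ given by the invariant polynomials $P$ of $X$ are meromorphic at these points;
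- *asymptotically flat* if it is immersed outside a compact set and its curvature tends to $0$ at infinity.

A *polygon* is a closed geodesic in the Tits boundary of $X$. It is *simple* if it is injective.

**Theorem 1.2.1** *(Main Theorem). For a complete minimal surface $u:\Sigma\to X$, the following are equivalent:*

*(i) the surface is polygonal;*

*(ii) its total curvature is finite;*

*(iii) it is algebraic;*

*(iv) it has finite topology and quadratic area growth.*

*These conditions imply asymptotic flatness, and are equivalent to it when $X$ has rank two.*

*When they hold, each end is asymptotic to the cone over a polygon. The length $L_j$ of this polygon is at least $2\pi$, and is an integer multiple of $2\pi/k$ for one of the degrees $k$ of the Weyl group. The total curvature equals*
$$2\pi\chi(\Sigma)-\sum_j L_j ,$$
*and the area of $u^{-1}(B_R)$ is asymptotic to $\frac12\sum_jL_jR^2$.*

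**Corollary 1.2.2.** *A complete minimal surface in $X$ is either a flat plane or has total curvature at most $-2\pi/k$, where $k$ is the largest degree of the Weyl group.*

If $X$ has rank two and no Euclidean factor, its Tits boundary is a graph with edges of length $\pi/h$, where $h\in\{2,3,4,6\}$. Our second result is an existence theorem in this setting.

**Theorem 1.2.3** *(Asymptotic Plateau problem). Let $X$ have rank two and no Euclidean factor. Every simple polygon is the polygon of a complete minimal plane $u:\mathbb C\to X$ of finite total curvature. If the polygon has $2(N+h)$ edges, the total curvature is $-2\pi N/h$.*

For $\mathrm{SL}_3(\mathbb R)$ or $\mathrm{SL}_3(\mathbb C)$, a simple polygon is any closed polygon of the real or complex projective plane with distinct vertices and distinct side lines. For $\mathrm{SO}_0(2,n+1)$ with $n\geq2$, it is any cycle of distinct isotropic lines in which consecutive lines span distinct isotropic planes.

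**Remark 1.2.4.** Finite topology is needed in (i), as Scherk's singly periodic surface shows. Asymptotic flatness does not imply (ii) in any rank at least three. Indeed $X$ then contains $\mathbb R^3$, and the complete minimal plane with Gauss map $G=\cos\sqrt z$ and height differential $G\,dz$ has infinite total curvature, while
$$|K|=16|G'|^2(1+|G|^2)^{-4}\leq 4/|z| .$$

We make no claim of uniqueness in Theorem 1.2.3, and we do not treat the Plateau problem for non-simple polygons or in higher rank.

### 1.3. Related works

#### 1.3.1. Euclidean spaces

For $X=\mathbb R^n$, the equivalence of (ii) and (iii) is the theorem of Chern and Osserman [4]. The description of the ends is due to Jorge and Meeks [20], and the equivalence with (iv) to Chen [3].

Collin, Kusner, Meeks and Rosenberg [7] used superharmonic functions to bound the area of ends trapped between planes or catenoids in $\mathbb R^3$. Section 5 builds on this idea. Colding and Minicozzi [5] obtain Euclidean volume growth for minimal submanifolds confined near a single plane.

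#### 1.3.2. The product $\mathbf H^2\times\mathbb R$

Here the theory was developed by Hauswirth and Rosenberg [15] and by Hauswirth, Nelli, Sa Earp and Toubiana [14]. Hauswirth, Menezes and Rodríguez [13] characterized finite total curvature by a polygonal boundary. Collin and Rosenberg [8] constructed graphs over ideal polygons.

#### 1.3.3. Positive polygons in rank two

Dumas and Wolf [9] matched polynomial cubic differentials with convex polygons. Related results are due to Tamburelli [27] for $\mathbf H^{2,1}$, to Tamburelli and Wolf [28] for $\mathbf H^{2,2}$, and to Evans [11] for $G_2$. Labourie, Toulisse and Wolf [22] solved the Plateau problem for semi-positive loops at the boundary of $\mathbf H^{2,n}$.

Theorem 1.2.1 is modelled on the main theorem of [24], from which we also take the idea of comparing the induced metric with a holomorphically defined flat metric. The surfaces in all these works come from cyclic Higgs bundles, and their boundaries satisfy a positivity condition. We use neither property.

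#### 1.3.4. Wild harmonic bundles

Condition (iii) says that the associated harmonic bundle is wild, in the terminology of Biquard–Boalch [1] and Mochizuki [23]. The estimates of Sections 2.3 and 3.1 are versions of Simpson's main estimate [26]. The equivalence of (ii) and (iii) follows rather directly from them and from Huber's theorem. The polygon of an end is a metric counterpart of its leading Stokes filtration.

#### 1.3.5. Higher rank hyperbolicity

Kleiner and Lang [21] fill top-dimensional cycles of the Tits boundary by area-minimizing currents, in a large class of nonpositively curved spaces. Their theorem does not control the topology of the filling. Theorem 1.2.3 produces a plane, of parabolic type and with polynomial differentials.

### 1.4. Overview of the proof

#### 1.4.1. The spectral metric

The differentials $P(\partial u)$ define a conformal metric $g_0$ bounded above by the induced metric $g$. The gap between them is controlled by the curvature. On an algebraic end, both metrics approach a flat cone at a polynomial rate. Straight segments of this cone are mapped to almost geodesics of $X$, and this produces the polygon.

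#### 1.4.2. Two radii

The function $r$ is convex. Near the cone over a polygon, we build from Busemann functions a second radius $\beta$. It is close to $r$, but its Hessian is bounded from above. A combination of $r$ and $\beta$ is superharmonic and grows like $\log r$, which forces quadratic area growth.

#### 1.4.3. An approximate calibration

In rank two, we take least area discs spanning large copies of the polygon. The difficulty is to keep them from drifting away. We use a $2$-form that is closed up to an exponentially small error. It forces almost all of their area to lie in the directions of the polygon, at every large scale.

### 1.5. Organization of the paper

Section 2 contains the background and defines the spectral metric. Section 3 describes algebraic ends. Section 4 derives algebraicity from area growth, and treats asymptotically flat surfaces. Section 5 bounds the area of polygonal surfaces. Section 6 proves Theorem 1.2.3, and Section 7 assembles the Main Theorem.

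## 2. Preliminaries

The letters $c$ and $C$ denote positive constants whose values may change from line to line. In statements about polygons, $c$ also names the polygon.

### 2.1. Symmetric spaces

References for this section are [2], [10] and [16].

#### 2.1.1. Invariant polynomials

Let $\mathfrak p=T_oX$, and let $\mathfrak a\subset\mathfrak p$ be tangent to a maximal flat. The Weyl group $W$ acts on $\mathfrak a$, trivially on the Euclidean factor. A polynomial on $\mathfrak p$ is *invariant* if the holonomy group preserves it. It then defines a parallel tensor on $X$.

By Chevalley's theorem, invariant polynomials restrict isomorphically to $W$-invariant polynomials on $\mathfrak a$. They are freely generated by homogeneous polynomials $P_i$, whose degrees $k_i$ are the *degrees* of $W$.

Thus every $Z\in\mathfrak p\otimes\mathbb C$ has the same invariants as some $Z_{\mathfrak a}\in\mathfrak a\otimes\mathbb C$, unique up to $W$. Let $|Z|_0$ be the Hermitian norm of $Z_{\mathfrak a}$. By homogeneity,
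$$c|Z|_0\leq\max_i|P_i(Z)|^{1/k_i}\leq C|Z|_0. \tag{1}$$

**Lemma 2.1.1.**

*(a) The function $|Z|_0^2$ is a positive linear combination of sums $\sum|m_i|^2$, where the $m_i$ are the roots of a monic polynomial whose coefficients are invariant polynomials of $Z$.*

*(b) If $A,B$ are orthonormal and $Z=(A-iB)/\sqrt2$, then $0\leq1-|Z|_0^2\leq C|K_X(A,B)|^{1/2}$, where $K_X$ is the sectional curvature.*

**Proof.** The quantities $|Z|^2$, $|Z|_0^2$ and $\langle R(A,B)B,A\rangle$ are sums over the de Rham factors. On the Euclidean factor, the coordinates are invariant and $|Z|_0=|Z|$.

On an irreducible factor, rescale so that the metric is the Killing form. The operator $M=\operatorname{ad}Z$ has adjoint $\operatorname{ad}\bar Z$ and Hilbert–Schmidt norm $|Z|$. Its characteristic polynomial is invariant and $\operatorname{ad}Z_{\mathfrak a}$ is normal. Hence $|Z|_0^2=\sum|m_i|^2$, where the $m_i$ are the eigenvalues of $M$. This gives (a).

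The commutator $[M,M^*]=i\operatorname{ad}[A,B]$ has squared norm $-\langle R(A,B)B,A\rangle$. So (b) follows from the inequalities of Schur and Henrici [17],
$$0\leq|M|^2-\sum|m_i|^2\leq C\,|[M,M^*]|. \qquad\square$$

#### 2.1.2. The Tits boundary

For a point $\xi$ at infinity, let $\sigma_\xi$ be the unit speed ray from $o$ to $\xi$. The angle $\angle(\xi,\eta)\in[0,\pi]$ is determined by
$$\lim_{t\to\infty}d(\sigma_\xi(t),\sigma_\eta(t))/t=2\sin\big(\angle(\xi,\eta)/2\big). \tag{2}$$
The associated length metric makes the boundary a spherical building $\partial_TX$. It is CAT(1), so a polygon has length at least $2\pi$.

By a *chamber* we mean a closed Weyl chamber at infinity, joined with the boundary of the Euclidean factor. Any two chambers lie in the boundary of a common maximal flat. A geodesic segment of length less than $\pi$ lies in the boundary of a flat plane, and is a finite union of segments contained in chambers.

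#### 2.1.3. Busemann functions

Let $t_\xi$ be minus the Busemann function of $\xi$, normalized by $t_\xi(o)=0$. It is smooth, concave and $1$-Lipschitz. For each chamber, identified with a subset of the unit sphere of $\mathfrak a$, the Iwasawa projection is a smooth $1$-Lipschitz map $\rho:X\to\mathfrak a$ such that $t_\xi=\langle\rho,\xi\rangle$ for all $\xi$ in that chamber.

Working in a flat that contains two given chambers at infinity, we obtain
$$t_\eta(\sigma_\xi(s))=s\cos\angle(\xi,\eta)+O(1), \tag{3}$$
uniformly for $\xi,\eta$ in any finite union of chambers.

### 2.2. Minimal surfaces

Let $g$ be the metric induced by $u$, and $K$ its curvature. We use the following standard facts.

- The Gauss equation gives $K=K_X(T\Sigma)-\frac12|\mathrm{II}|^2\leq0$.
- Convex functions on $X$ restrict to subharmonic functions, and $\Delta_g r^2\geq4$. The ratio $\operatorname{Area}(u^{-1}(B_R))/R^2$ is nondecreasing as long as $u^{-1}(B_R)$ is relatively compact.
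- In a conformal coordinate, $|du|^2$ is subharmonic. An energy bound on a disc therefore bounds $du$, and then all higher derivatives, on smaller discs.
- Every compact domain $\Omega\subset\Sigma$ satisfies $\operatorname{Area}(\Omega)\leq C\operatorname{Length}(\partial\Omega)^2$, by Hoffman and Spruck [18].

*Quadratic area growth* means that the intrinsic balls of radius $R$ about a fixed point have area $O(R^2)$.

**Theorem 2.2.1** *(Huber [19], Hartman [12]). A complete Riemannian surface with integrable curvature has finite topology and quadratic area growth.*

This applies in the presence of finitely many branch points, after smoothing the metric near them.

### 2.3. The spectral metric

Since $u$ is harmonic and invariant polynomials are parallel, $P_i(u_z)\,dz^{k_i}$ is a holomorphic differential. We have $g=2|u_z|^2|dz|^2$.

**Definition 2.3.1.** The *spectral metric* of $u$ is $g_0=2|u_z|_0^2\,|dz|^2$.

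By Lemma 2.1.1 and the Gauss equation, at every immersed point
$$0\leq1-g_0/g\leq C|K|^{1/2}. \tag{4}$$

**Lemma 2.3.2.** *If $g_0\leq\Lambda^2|dz|^2$ on a closed coordinate disc $\{|z|\leq1\}$, then $g\leq C(1+\Lambda)^2|dz|^2$ at its center.*

**Proof.** Write $g=e^{2\psi}|dz|^2$, and consider a maximum point of $e^\psi(1-|z|^2)$. At this point
$$-Ke^{2\psi}=\Delta\psi\leq4(1-|z|^2)^{-2}.$$
Either $e^{2\psi}\leq2\Lambda^2$ there, or $-K\geq c$ by (4). In both cases the maximum is at most $C(1+\Lambda)$. □

## 3. The ends of algebraic surfaces

In this section $u$ is complete and algebraic. We show that each end is asymptotic to a flat cone, first intrinsically and then in $X$. Fix an end, with conformal coordinate $z$, $|z|\geq1$.

### 3.1. The induced metric

By Lemma 2.1.1(a) and Puiseux's theorem, either $g_0$ vanishes identically or
$$g_0=a^2|z|^{2d-2}\big(1+O(|z|^{-\delta})\big)|dz|^2$$
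with $a,\delta>0$ and $d\in\mathbb Q$. In the second case, (1) shows that $k_i(d-1)$ is the order of growth of the meromorphic function $P_i(u_z)$ for some $i$. Hence $k_id$ is an integer.

**Lemma 3.1.1.** *The metric $g_0$ does not vanish identically, and $d>0$.*

**Proof.** Otherwise $g_0\leq C|d\log z|^2$. Lemma 2.3.2, applied in the coordinate $\log z$, shows that the circles $\{|z|=R\}$ have bounded length. By the isoperimetric inequality, the end has finite area.

The same inequality shows that intrinsic balls of radius $R$ have area at least $cR^2$. By completeness the end contains arbitrarily large balls, a contradiction. □

Put $L=2\pi d$, $s=(a/d)|z|^d$ and $\theta=d\arg z\in\mathbb R/L\mathbb Z$. Let $g_L=ds^2+s^2d\theta^2$ be the flat cone metric of angle $L$. For a new exponent $\delta\in(0,1]$ we have
$$g_0=(1+O(s^{-\delta}))g_L.$$
Since $g\geq g_0$, there are no branch points for large $s$, and we write $g=e^{2\psi}g_L$. In the rest of Section 3, derivatives and integrals refer to $g_L$.

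**Proposition 3.1.2.** *We have $|\psi|\leq Cs^{-\delta}$ and*
$$\int_{\{s\geq R\}}|\nabla du|^2\leq CR^{-\delta}. \tag{5}$$
*Moreover $K$ tends to $0$ at infinity.*

**Proof.** The lower bound on $\psi$ follows from $g\geq g_0$. Lemma 2.3.2 shows that $\psi$ is bounded above.

Let $A$ be large. Where $\psi\geq As^{-\delta}$ we have $g_0/g\leq e^{-\psi}$, so (4) gives
$$\Delta\psi=-Ke^{2\psi}\geq c\psi^2,$$
with $c$ independent of $A$. Fix a large $s_0$ and $\varepsilon>0$. For $A$ large, the function $\psi-As^{-\delta}-\varepsilon\log(s/s_0)$ is nonpositive on $\{s=s_0\}$, and it tends to $-\infty$. At a positive interior maximum we would have
$$cA^2s^{-2\delta}\leq\Delta\psi\leq A\delta^2s^{-\delta-2},$$
which is false when $A>1/c$. Letting $\varepsilon$ tend to $0$ gives $\psi\leq As^{-\delta}$.

Take a cutoff $\zeta$ equal to $1$ on $\{R\leq s\leq2R\}$, supported in $\{R/2\leq s\leq4R\}$, with $|\nabla^j\zeta|\leq CR^{-j}$. Since $\Delta\psi\geq0$, integration by parts gives
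$$\int\zeta\,\Delta\psi=\int\psi\,\Delta\zeta\leq CR^{-\delta},$$
$$\int\zeta^2|\nabla\psi|^2\leq2\int\zeta^2|\psi|\,\Delta\psi+4\int\psi^2|\nabla\zeta|^2\leq CR^{-2\delta}.$$
The tangential part of $\nabla du$ is bounded by $C|\nabla\psi|$. By the Gauss equation, the square of its normal part is bounded by $C\Delta\psi$. Summing over dyadic annuli proves (5).

Finally, $du$ is bounded, so all derivatives of $\psi$ are bounded. As $\psi$ tends to $0$, interpolation shows that $\Delta\psi$, and hence $K$, tends to $0$. □

### 3.2. The polygon of an end

Put $\eta=\delta/8$.

**Lemma 3.2.1.** *Let $I$ be a straight segment for $g_L$, of length $\ell\leq4R$, contained in $\{s\geq2R^{1-\eta}\}$. The images of its endpoints are at distance $\ell+O(R^{1-\eta})$.*

**Proof.** Consider the translates of $I$ in the normal direction by at most $R^{1-\eta}$. They sweep out a strip of area $O(R^{2-\eta})$, which covers part of $\{s\geq R^{1-\eta}\}$ with bounded multiplicity. By (5) and the Cauchy–Schwarz inequality, one translate $I'$ satisfies
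$$\int_{I'}|\nabla du|\leq CR^{\eta-1}\,R^{1-\eta/2}\,R^{-(1-\eta)\delta/2}\leq CR^{-\eta}.$$

Let $\gamma$ be the image of $I'$, parametrized by $g_L$-arclength. Its speed is $1+O(R^{-\eta})$. By convexity of the distance, $f(t)=d(\gamma(0),\gamma(t))$ satisfies $f''\geq-|\nabla_t\gamma'|$, and $f'(0^+)=|\gamma'(0)|$. Thus $f'=1+O(R^{-\eta})$ throughout. Passing from $I'$ to $I$ moves the endpoints by $O(R^{1-\eta})$. □

**Theorem 3.2.2.** *There is a polygon $c:\mathbb R/L\mathbb Z\to\partial_TX$ of length $L$ such that*
$$d\big(u(s,\theta),\sigma_{c(\theta)}(s)\big)\leq Cs^{1-\eta/2}. \tag{6}$$

**Proof.** Apply Lemma 3.2.1 to the radial segment from $s=2R^{1-\eta}$ to $s=R$. This gives
$$r(u(R,\theta))=R+O(R^{1-\eta}). \tag{7}$$

Fix $\theta$, and let $\gamma_R$ be the ray from $o$ through $u(R,\theta)$. For $R\leq R'\leq2R$, the triangle with vertices $o$, $u(R,\theta)$, $u(R',\theta)$ has sides $R$, $R'$, $R'-R$, up to $O(R^{1-\eta})$. Comparison with the Euclidean plane gives $d(\gamma_R(R),\gamma_{R'}(R))\leq CR^{1-\eta/2}$. By convexity,
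$$d(\gamma_R(t),\gamma_{R'}(t))\leq CtR^{-\eta/2}\qquad(t\leq R).$$
These errors are summable over dyadic scales. Hence $\gamma_R$ converges to a ray $\sigma_{c(\theta)}$, and (6) holds.

If $|\theta-\theta'|\leq\pi/2$, apply Lemma 3.2.1 to the chord from $(R,\theta)$ to $(R,\theta')$. Together with (6) and (2), it gives $\angle(c(\theta),c(\theta'))=|\theta-\theta'|$. So $c$ is a closed geodesic of length $L$. □

We call $c$ the *polygon of the end*. Estimate (6) is the meaning of "asymptotic" in Theorem 1.2.1.

### 3.3. The total curvature

**Proposition 3.3.1.** *A complete algebraic surface is polygonal and asymptotically flat. If its ends have polygons of lengths $L_j$, then its total curvature is $2\pi\chi(\Sigma)-\sum L_j$, and $\operatorname{Area}(u^{-1}(B_R))\sim\frac12\sum L_jR^2$. In particular it has quadratic area growth.*

**Proof.** Properness and the area asymptotics follow from (7) and Proposition 3.1.2, which also gives asymptotic flatness. A polygon is a finite union of short segments, and the cone over each of them is at bounded distance from a flat plane. So (6) shows that the surface is polygonal.

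Put $m(R)=\int\psi(R,\theta)\,d\theta$. The total geodesic curvature of the circle $\{s=R\}$ for $g$ is $L+Rm'(R)$. The function $m$ is convex in $\log R$ and tends to $0$, so $Rm'(R)$ tends to $0$. The Gauss–Bonnet formula, with branch points, gives the total curvature. □

## 4. Surfaces with quadratic area growth

We now go from metric hypotheses to holomorphic data.

### 4.1. Algebraicity

**Theorem 4.1.1.** *A complete minimal surface with finite topology and quadratic area growth is algebraic.*

**Proof.** Let $\varrho$ be the intrinsic distance to a fixed point. Choose $\varrho_0>1$ such that $\{\varrho\leq\varrho_0\}$ contains a compact core of $\Sigma$, whose complement is a union of annuli.

For $\tau\geq\varrho_0^2$, let $\zeta_\tau$ equal $0$ on $\{\varrho\leq\varrho_0\}$, equal $1$ on $\{\varrho\geq\tau\}$, and be affine in $\log\varrho$ in between. Quadratic area growth gives
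$$\int|\nabla\zeta_\tau|^2\leq C/\log\tau. \tag{8}$$
Hence every annular end has infinite modulus, and is conformally $\{|z|\geq1\}$.

Let $z_0$ be a point of such an end where $r\circ u$ is very large, and put $\tau=\frac12r(u(z_0))$. Since $r\circ u$ is subharmonic, the component of $\{r\circ u>\frac32\tau\}$ containing $z_0$ is unbounded. On this component $\varrho\geq\tau$. So $\zeta_\tau$ takes the value $1$ on every circle $\{|z|=t\}$ with $|z_0|\leq t\leq2|z_0|$. There are two cases.

- If $\zeta_\tau\geq1/2$ on one of these circles, then its energy is at least $c/\log(2|z_0|)$, because it vanishes on $\{|z|=1\}$.
- Otherwise it oscillates by at least $1/2$ on each of them, and its energy is at least $c$.

By (8), in both cases $\log\tau\leq C\log(2|z_0|)$. Thus $r\circ u$ has polynomial growth in $z$.

The inequality $\Delta(r\circ u)^2\geq2|du|^2$ bounds the energy of $u$ on unit discs by a polynomial in $|z|$. So $|u_z|$ has polynomial growth, and each $P_i(u_z)$ is meromorphic at infinity. □

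### 4.2. Asymptotically flat surfaces in rank two

**Proposition 4.2.1.** *If $X$ has rank two, a complete asymptotically flat minimal surface has finite topology and quadratic area growth.*

**Proof.** The metric of $X$ is an invariant polynomial, so conformality makes $(u_z)_{\mathfrak a}$ isotropic. The isotropic vectors of $\mathfrak a\otimes\mathbb C\simeq\mathbb C^2$ form two conjugate lines.

Choose a real homogeneous invariant polynomial $P$, of degree $k>0$, which does not vanish on them. Then $g_0$ is a constant multiple of $|P(u_z)|^{2/k}|dz|^2$, and is flat away from its zeros.

By (4), we have $g/2\leq g_0\leq g$ outside a compact set. Modifying $g_0$ on a compact set gives a complete metric with compactly supported curvature. Theorem 2.2.1 applies to this metric, and its conclusions pass to $g$. □

## 5. The area growth of polygonal surfaces

This section proves the following theorem, which makes no assumption on the topology of $\Sigma$.

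**Theorem 5.0.1.** *Let $u:\Sigma\to X$ be a proper minimal surface whose distance to a finite union of flat planes is $O(r^\alpha)$ at infinity, with $0<\alpha<1$. Then $\operatorname{Area}(u^{-1}(B_R))=O(R^2)$.*

Fix $\alpha'\in(\alpha,1)$ and put $\delta=1-\alpha'$. Gradients and Laplacians on $\Sigma$ now refer to $g$. We write $r$ for $r\circ u$.

### 5.1. A second radius

**Proposition 5.1.1.** *Outside a compact subset of $\Sigma$ there is a locally $C^{1,1}$ function $\beta$ such that, almost everywhere,*
$$|\beta-r|\leq Cr^{1-\delta},\qquad|\nabla\beta|\leq1+Cr^{-\delta},\qquad\Delta\beta\leq\frac{1+Cr^{-\delta}}{r}. \tag{9}$$

The idea is to take the largest of the functions $t_\xi$, for $\xi$ in the boundary of the planes. This maximum may have convex creases near the points where $\xi$ changes chamber or where two planes meet. We remove them by giving the vertices a small advantage.

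#### 5.1.1. The graph at infinity

Let $\mathcal P\subset\partial_TX$ be the union of the boundaries of the planes. Subdivide it into a finite graph whose edges have length less than $\pi/4$, are each contained in a chamber, and meet only at their endpoints.

Then insert a new vertex on each edge at the same small distance from each old vertex. After this step, *two edges with a common vertex either have the same length or make an angle $\pi$*. Distinct edges always make a positive angle, since they lie in the boundary of a common flat.

For a vertex $v$, put
$$T_v=t_v-|t_v|^{\alpha'}.$$
Let $e=[v,v']$ be an edge. It spans a Euclidean plane $\Pi_e\subset\mathfrak a$. Define $\rho_e:X\to\Pi_e$ by $\langle\rho_e,v\rangle=T_v$ and $\langle\rho_e,v'\rangle=T_{v'}$. Finally put
$$\beta_e=\max_{\xi\in e}\langle\rho_e,\xi\rangle,\qquad\beta=\max_e\beta_e .$$

Every point $x\in u(\Sigma)$ with $r=r(x)$ large lies within $O(r^\alpha)$ of $\sigma_\xi(r)$ for some $\xi\in\mathcal P$. By (3),
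$$t_\eta(x)=r\cos\angle(\xi,\eta)+O(r^\alpha)\qquad(\eta\in\mathcal P). \tag{10}$$
Since $\langle\rho_e,\eta\rangle=t_\eta+O(r^{\alpha'})$ for $\eta\in e$, the first inequality in (9) follows.

#### 5.1.2. Absence of creases

**Lemma 5.1.2.** *Let $x$ and $\xi$ be as above, and let $e$ be an edge containing $\xi$. If $r$ is large enough, then $\beta=\beta_e$ on a neighborhood of $x$ in $X$.*

**Proof.** Fix a small $\theta_0>0$. By (10), an edge $e'$ whose distance to $\xi$ is bounded below satisfies $\beta_{e'}(x)\leq(1-c)r<\beta_e(x)$. We may therefore assume that $\xi$ is at distance $\theta\leq\theta_0$ from an endpoint $v$ of $e$, and consider only the edges through $v$.

Let $e'=[v,v']$ be such an edge, of length $\ell'$, making an angle $\gamma$ with $e$. We allow $e'=e$, in which case $\gamma=0$. The component of $\rho_{e'}$ orthogonal to $v$ is
$$y_{e'}=\frac{T_{v'}-T_v\cos\ell'}{\sin\ell'} .$$
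For $\theta_0$ small, we have near $x$
$$\beta_{e'}^2=T_v^2+\max(y_{e'},0)^2. \tag{11}$$

The edges $e$ and $e'$ lie in a common round sphere, so
$$\cos\angle(\xi,v')=\cos\theta\cos\ell'+\sin\theta\sin\ell'\cos\gamma .$$
Substituting in (10), we get
$$y_{e'}(x)=r\sin\theta\cos\gamma-m(\ell')\,r^{\alpha'}+O(\theta r^{\alpha'}+r^\alpha),$$
where $m(\ell)=\big((\cos\ell)^{\alpha'}-\cos\ell\big)/\sin\ell$ is positive.

Suppose $e'\neq e$ and $y_{e'}(x)\geq0$. Then $\gamma\neq\pi$ and $r\theta\geq cr^{\alpha'}$. As $\gamma\neq\pi$, the two edges have the same length. Therefore
$$y_e(x)-y_{e'}(x)=r\sin\theta\,(1-\cos\gamma)+O(\theta r^{\alpha'}+r^\alpha)>0 .$$

In all cases $y_{e'}<\max(y_e,0)$ at $x$, and hence near $x$. We conclude by (11). □

**Proof of Proposition 5.1.1.** It suffices to estimate $\beta_e$ near $x$, where $e=[v,v']$ contains $\xi$. There $t_v,t_{v'}\geq r/2$.

The differential of $\rho_e$ differs by $O(r^{-\delta})$ from that of the Iwasawa projection followed by the orthogonal projection to $\Pi_e$. So $|d\rho_e|\leq1+Cr^{-\delta}$ in operator norm. Since $t_v$ is concave, $\operatorname{Hess}T_v\leq Cr^{-1-\delta}$, and similarly for $v'$. For $\eta\in e$, the function $\langle\rho_e,\eta\rangle$ is a nonnegative combination of $T_v$ and $T_{v'}$. Hence
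$$\operatorname{Hess}\langle\rho_e,\eta\rangle\leq Cr^{-1-\delta}\qquad(\eta\in e).$$

Now $\beta_e=N\circ\rho_e$, where $N(H)=\max_{\eta\in e}\langle H,\eta\rangle$. In the region considered, $N$ is $C^{1,1}$ and its gradient belongs to $e$. Its Hessian has rank at most one and norm at most $1/N$. Since $u$ is minimal, the chain rule gives the last two inequalities of (9). □

### 5.2. A superharmonic function

**Proposition 5.2.1.** *Outside a compact subset of $\Sigma$ there is a superharmonic function $\Phi=\log r+o(1)$.*

**Proof.** Put $f=r-\beta=O(\beta^{1-\delta})$ and $b=|\nabla\beta|^2$. Hessian comparison gives $\Delta r\geq(2-|\nabla r|^2)/r$. We also have $|\nabla r|^2\leq b+C|\nabla f|$. With (9), this yields
$$\beta\,\Delta\beta\leq1+O(\beta^{-\delta}),\qquad\beta\,\Delta f\geq1-b-C|\nabla f|-O(\beta^{-\delta}). \tag{12}$$

Let $\varepsilon=\delta/4$ and $\mu=\beta^{-\varepsilon}$. Define
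$$\Phi=\log\beta-\beta^{-\varepsilon}-\frac{2f}{\beta}-\frac{f^2}{\beta^{2-2\varepsilon}} .$$
Then $\Phi=\log r+o(1)$. As a function of $(\beta,f)$, it satisfies
$$\beta\Phi_\beta=1+\varepsilon\mu+O(\mu^2),\qquad\beta\Phi_f=-2+O(\mu^2),$$
$$\beta^2\Phi_{\beta\beta}=-1-\varepsilon(1+\varepsilon)\mu+O(\mu^2),\qquad\beta^2\Phi_{\beta f}=O(1),\qquad\beta^2\Phi_{ff}=-2\mu^{-2}.$$

Since $\Phi_\beta>0>\Phi_f$, the one-sided bounds (12) give
$$\beta^2\Delta\Phi\leq1+\varepsilon\mu-2(1-b)-\big(1+\varepsilon(1+\varepsilon)\mu\big)b+C|\nabla f|-2\mu^{-2}|\nabla f|^2+O(\mu^2).$$
The two terms involving $\nabla f$ add up to at most $C\mu^2$. Rearranging,
$$\beta^2\Delta\Phi\leq-\varepsilon^2\mu-(1-b)(1-\varepsilon\mu-\varepsilon^2\mu)+O(\mu^2).$$
By (9), $1-b\geq-C\mu^2$. So the right-hand side is negative when $\beta$ is large. □

### 5.3. The area bound

**Proof of Theorem 5.0.1.** The function $\Phi$ is proper. Put
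$$E(\tau)=\int_{\{\tau<\Phi<\tau+1\}}|\nabla\Phi|^2 .$$
Fix a large $\tau_0$, and let $\tau\geq\tau_0+1$. Test the inequality $\Delta\Phi\leq0$ against $\min(\Phi-\tau_0,\,1,\,\tau+1-\Phi)_+$. This gives $E(\tau)\leq E(\tau_0)$.

Let $\zeta=\min(1,\tau+1-\Phi)_+$, extended by $1$ over the compact part of $\Sigma$. Since $\Delta r^2\geq4$,
$$4\int\zeta^2\leq-4\int\zeta\,r\,\langle\nabla\zeta,\nabla r\rangle\leq4\Big(\int\zeta^2\Big)^{1/2}\Big(\int r^2|\nabla\zeta|^2\Big)^{1/2}.$$
On the support of $\nabla\zeta$ we have $r\leq Ce^\tau$. Hence $\int\zeta^2\leq Ce^{2\tau}E(\tau_0)$. Taking $\tau=1+\log R$ proves the theorem. □

## 6. The Plateau problem in rank two

In this section $X$ has rank two and no Euclidean factor, and $c$ is a simple polygon of length $L$. We construct the surface of Theorem 1.2.3 as a limit of compact discs.

### 6.1. Least area discs

The curve $\Gamma_R(\theta)=\sigma_{c(\theta)}(R)$ is a piecewise smooth Jordan curve. It bounds a cone made of flat sectors, of area $LR^2/2$.

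By Morrey's theorem [25], $\Gamma_R$ bounds a conformal harmonic disc $u_R:\mathbf D\to X$ of least area. This map is continuous up to the boundary, where it parametrizes $\Gamma_R$ monotonically. By monotonicity of the area ratio,
$$\operatorname{Area}\big(u_R^{-1}(B_s)\big)\leq Ls^2/2\qquad(s\leq R). \tag{13}$$

### 6.2. An approximate calibration

Let $\mathcal F$ be the compact manifold of chambers. Call $x\in X$ *regular* if the ray from $o$ through $x$ ends in the interior of a chamber $e(x)\in\mathcal F$. Let $\vartheta(x)\in(0,\pi/h)$ be its angular position in that chamber, measured from the vertex of a fixed type.

In these polar coordinates, the forms $dr$ and $r\,d\vartheta$ are orthonormal. Lengths along $\mathcal F$ are multiplied by the hyperbolic sines of the positive roots. Therefore, when $\vartheta$ stays in a compact subinterval and $r\geq1$, there is $\kappa>0$ such that
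$$|de|\leq C\exp(-\kappa r). \tag{14}$$

For $\mathcal N\subset\mathcal F$ open, let $V(\mathcal N)$ be the open set of regular points $x$ with $e(x)\in\mathcal N$.

**Proposition 6.2.1.** *Let $\mathcal N$ be an open set containing the edges of $c$, and let $\varepsilon>0$. There is a constant $C$ such that, for all $2\leq s\leq R$,*
$$\operatorname{Area}\big(u_R^{-1}(V(\mathcal N)\cap B_s)\big)\geq(L-\varepsilon)s^2/2-C. \tag{15}$$

**Proof.** Let $n$ be the number of edges, so that $L=n\pi/h$. Choose three smooth functions.

- A compactly supported $\tau:(0,\pi/h)\to[0,1]$ with $n\int\tau\geq L-\varepsilon$.
- A function $f:\mathcal F\to[-1,1]$ supported in $\mathcal N$, equal to $1$ at the edges of $c$ along which $\vartheta$ increases, and to $-1$ at the others. This is possible because $c$ is simple.
- A function $\zeta:\mathbb R\to[0,1]$ supported in $(1,s)$, with $\int\zeta(t)\,t\,dt\geq s^2/2-1$.

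Only $\zeta$ depends on $s$. Put $A(r)=\int_0^r\zeta(t)\,t\,dt\leq r^2/2$. The form
$$\omega=A(r)\,f(e)\,\tau(\vartheta)\,d\vartheta$$
extends smoothly by zero to $X$, and
$$d\omega=\zeta f\tau\;dr\wedge r\,d\vartheta+A\tau\;d(f\circ e)\wedge d\vartheta .$$

The first term has comass at most $1$ and is supported in $V(\mathcal N)\cap B_s$. By (14), the second has norm at most $Cr\exp(-\kappa r)$. By (13), its integral over $u_R$ is bounded independently of $s$ and $R$. Finally, Stokes' theorem gives
$$\Big|\int_{\mathbf D}u_R^*\,d\omega\Big|=\int_{\Gamma_R}\omega=A(R)\,n\int\tau\geq(s^2/2-1)(L-\varepsilon). \qquad\square$$

In particular, there is $s_0$ such that every $u_R$, for $R$ large, sends some point $p_R\in\mathbf D$ into $B_{s_0}$.

### 6.3. The limit surface

**Proposition 6.3.1.** *After affine changes of coordinate, a subsequence of $(u_R)$ converges smoothly on the compact subsets of a simply connected domain $S\subset\mathbb C$ to a complete minimal surface $u:S\to X$.*

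**Proof.** Put $s_j=2^{j+1}s_0$. For $R$ large, let $\Omega_{R,j}$ be the component of $u_R^{-1}(B_{s_j})$ containing $p_R$. It is simply connected by the maximum principle. Let $\varphi_{R,j}:\mathbf D\to\Omega_{R,j}$ be a Riemann map sending $0$ to $p_R$.

We claim that there are radii $0<a_j<b_j<1$, independent of $R$, such that
$$\varphi_{R,j+1}(\mathbf D_{a_j})\subset\Omega_{R,j}\subset\varphi_{R,j+1}(\mathbf D_{b_j}). \tag{16}$$
Here $\mathbf D_a=\{|z|<a\}$. By (13), the maps $u_R\circ\varphi_{R,j+1}$ have bounded energy. Their gradients are thus bounded on compact sets, which gives the first inclusion.

For the second inclusion, consider $\min(1,2-r/s_j)$ on $\Omega_{R,j+1}$. This function equals $1$ on $\Omega_{R,j}$, vanishes on the boundary, and has energy at most $2L$ by (13). By Grötzsch's theorem, a connected subset of $\mathbf D$ that contains $0$ and has bounded capacity stays away from the unit circle. This proves the claim.

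Change coordinate affinely so that $p_R=0$ and $\varphi_{R,0}'(0)=1$. By (16) and the Schwarz lemma, $|\varphi_{R,j}'(0)|$ is bounded above and below for each $j$. By Koebe's theorem, along a subsequence, each $\varphi_{R,j}$ converges to a univalent map. Let $\Omega_j$ be its image. By (16), $\Omega_j$ is relatively compact in $\Omega_{j+1}$, so $S=\bigcup\Omega_j$ is simply connected.

The gradient bounds give a smooth subsequential limit $u:S\to X$, which is conformal and harmonic. Each point of $\partial\Omega_j$ is a limit of points of $\partial\Omega_{R,j}$, so $r\circ u=s_j$ on $\partial\Omega_j$. Thus $u$ is nonconstant. A divergent path crosses $\partial\Omega_j$ for all large $j$, so it has infinite length. □

### 6.4. Identification of the polygon

**Proof of Theorem 1.2.3.** By Fatou's lemma, $u$ satisfies (13) for every $s$. It therefore has quadratic area growth, and is algebraic by Theorem 4.1.1. Since $S$ is simply connected, it is conformally $\mathbb C$. By Theorem 3.2.2, its single end has a polygon $c'$. By Proposition 3.3.1 and (13), the length of $c'$ is at most $L$.

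Suppose that $c'$ contains an edge $e'$ which is not an edge of $c$. Choose disjoint open sets $\mathcal N\supset\{\text{edges of }c\}$ and $\mathcal N'\ni e'$ in $\mathcal F$, and let $\varepsilon<\pi/h$. Subtracting (15) from (13) and passing to the limit gives
$$\operatorname{Area}\big(u^{-1}(V(\mathcal N')\cap B_s)\big)\leq\varepsilon s^2/2+C .$$
On the other hand, (6) and Proposition 3.1.2 show that this area is at least $(\pi/h-o(1))s^2/2$. This is a contradiction.

Hence $c'$ runs inside the embedded circle $c$. Being locally geodesic, it covers $c$. Its length is at most $L$, so $c'=c$ up to reparametrization. By Proposition 3.3.1, the total curvature is $2\pi-L$. This equals $-2\pi N/h$ when $c$ has $2(N+h)$ edges. □

## 7. Main theorem

We now assemble the results of Sections 3, 4 and 5.

**Proof of Theorem 1.2.1.** By Proposition 3.3.1, (iii) implies (i), (ii) and asymptotic flatness.

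By Theorem 2.2.1, (ii) implies (iv). By Theorem 5.0.1, (i) implies (iv), since an intrinsic ball is contained in the preimage of an extrinsic ball of the same radius. By Theorem 4.1.1, (iv) implies (iii). The four conditions are therefore equivalent. In rank two, asymptotic flatness implies (iv) by Proposition 4.2.1.

The polygons are given by Theorem 3.2.2. Their lengths $L_j=2\pi d_j$ are at least $2\pi$ by Section 2.1.2. By Section 3.1, $kd_j$ is an integer for some degree $k$ of $W$. The formulas for the total curvature and the area are those of Proposition 3.3.1. □

**Proof of Corollary 1.2.2.** We may assume that the total curvature is finite. If $\chi(\Sigma)\leq0$, it is at most $-2\pi$. Otherwise $\Sigma$ is a plane, and the total curvature $2\pi-L_1$ is either zero or at most $-2\pi/k$. If it is zero, there are no branch points and $K$ vanishes. The Gauss equation then shows that the surface is a flat plane. □

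The Main Theorem also gives the converse of the holomorphic statement in [24].

**Corollary 7.0.1.** *A complete maximal surface in $\mathbf H^{2,n}$ of parabolic type, with polynomial quartic differential, is bounded by a lightlike polygon.*

**Proof.** Let $g$ be its induced metric, whose curvature $K$ lies in $[-1,0]$. Its Gauss map is a minimal surface in the symmetric space of $\mathrm{SO}_0(2,n+1)$, see [6]. The metric induced by the Gauss map is a constant multiple of $(2+K)g$, and is therefore complete. Its spectral metric is a constant multiple of $|\varphi_4|^{1/2}$, where $\varphi_4$ is the quartic differential.

By (1), the Gauss map is algebraic. So $g$ has quadratic area growth. For a Hadamard surface this forces finite total curvature, and we conclude by [24, Theorem 1.2.1]. □
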